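\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\newcommand{\vep}{\varepsilon}
\newcommand{\R}{{\bf R}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\lam}{\lambda}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\one}{\mathbf{1}}
\begin{document}

\title[Unconditional uniqueness and singular standing waves]{Unconditional uniqueness and singular standing waves for the nonlinear Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study uniqueness in $C([0,T];H^s(\R^N))$ for the equation $i\partial_t u+\Delta u=f(u)$, where $f$ grows like a power $p$. We treat the whole range in which $H^s$ is not supercritical and $f(u)$ is locally integrable, and prove that uniqueness holds unless $(N,p,s)=(4,2,0)$. This includes the cubic equation in $H^{1/2}(\R^3)$ and the mass-critical equation in $L^2(\R^N)$, $N\geq5$. In the exceptional case, singular standing waves give a continuum of solutions of the focusing equation for every initial value.
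\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the uniqueness of solutions to the Cauchy problem
\begin{equation}
i\partial_t u+\Delta u=f(u),\quad x\in\R^N,\ 0<t<T,\qquad u(0)=u_0,
\label{nls}
\end{equation}
where $N\geq1$ and $f:{\bf C}\to{\bf C}$ satisfies, for some $p>1$,
\begin{equation}
f(0)=0,\qquad |f(z_1)-f(z_2)|\leq C_f(1+|z_1|^{p-1}+|z_2|^{p-1})|z_1-z_2|.
\label{f}
\end{equation}
The model case is $f(u)=\pm|u|^{p-1}u$, for which the scaling $u\mapsto\lam^{2/(p-1)}u(\lam x,\lam^2t)$ preserves the equation. The minus sign is called focusing.

Solutions with $u_0\in H^s$ are usually constructed in an auxiliary Strichartz space, and the construction gives uniqueness only in that space \cite{Tsu,CaWe,Caz}. Following Kato \cite{Kat}, we say that \emph{unconditional uniqueness} holds in $H^s$ if, for every $u_0$ and $T$, (\ref{nls}) has at most one distributional solution in $C([0,T];H^s)$. For $0\leq s<N/2$, the natural range for this question is
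\begin{equation}
1<p\leq\min\left\{\frac{2N}{N-2s},\ 1+\frac{4}{N-2s}\right\}.
\label{range}
\end{equation}
The first bound makes $f(u)$ locally integrable, and the second says that $H^s$ is not supercritical for the scaling.

Kato \cite{Kat} proved unconditional uniqueness for $s\geq N/2$, for $N=1$ under (\ref{range}), and for
$$
N\geq2,\qquad 0\leq s<\frac N2,\qquad p<1+\frac{\min\{4,\,2+2s\}}{N-2s}.
$$
The critical power with $s\geq1$ is covered by the endpoint Strichartz estimate; see \cite[Section 4.2]{Caz}. For $0<s<1$ and nonlinearities of power type, Kato's range was enlarged by Furioli and Terraneo \cite{FuTe}, Rogers \cite{Rog}, Win and Tsutsumi \cite{WiTs}, and Han and Fang \cite{HaFa}. Their tools include Besov spaces of negative order and non-admissible Strichartz estimates. To our knowledge, these works leave open the cubic equation in $H^{1/2}(\R^3)$, the powers $p>1+2/N$ in $L^2(\R^N)$, and, in each dimension $N\geq3$, the upper part of (\ref{range}) for small $s>0$. Our main result covers all of (\ref{range}).

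\begin{theorem}
\label{thm1}
Let $N\geq1$ and $0\leq s<N/2$, and assume $(\ref{f})$ and $(\ref{range})$.

{\rm (i)} If $(N,p,s)\neq(4,2,0)$, then unconditional uniqueness holds in $H^s(\R^N)$.

{\rm (ii)} Let $N=4$ and $f(u)=-|u|u$. For every $u_0\in L^2(\R^4)$ there exists $T>0$ such that $(\ref{nls})$ has a continuum of solutions in $C([0,T];L^2)$.
\end{theorem}

\begin{remark}
Part (i) needs no sign condition and no smoothness of $f$ beyond (\ref{f}). Part (ii) shows that the exception cannot be removed for the class (\ref{f}). We do not decide whether the particular defocusing equation $f(u)=|u|u$ has unconditional uniqueness in $L^2(\R^4)$.
\end{remark}

The exception has a counterpart for the heat equation $\partial_tu=\Delta u+|u|^{p-1}u$. There, uniqueness holds in $C([0,T];L^q)$ for $q\geq\max\{p,N(p-1)/2\}$, apart from the doubly critical case
\begin{equation}
N\geq3,\qquad q=p=\frac{N}{N-2};
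\label{dc}
\end{equation}
see \cite{BrCa}. In that case it fails, by the results of Ni and Sacks \cite{NiSa}, Terraneo \cite{Ter}, and Matos and Terraneo \cite{MaTe}. Although $e^{it\Delta}$ is unbounded on $L^q$ for $q\neq2$, the same condition turns out to govern (\ref{nls}).

\begin{theorem}
\label{thm2}
Assume $(\ref{f})$, and let $\max\{2,p,N(p-1)/2\}\leq q<\infty$. Unless $(\ref{dc})$ holds, $(\ref{nls})$ has at most one solution in $C([0,T];L^2\cap L^q)$.
\end{theorem}

With $q=2N/(N-2s)$, Theorem \ref{thm2} gives Theorem \ref{thm1} (i) except for $(N,p,s)=(3,3,1/2)$. This case is doubly critical, and its proof uses the square summability of the dyadic pieces of a function in $H^{1/2}=B^{1/2}_{2,2}$. No weaker power summability is sufficient.

\begin{theorem}
\label{thm3}
Let $N=3$, $f(u)=-|u|^2u$ and $\ell>2$. Then there exist $u_0$ and $T>0$ such that $(\ref{nls})$ has two distinct solutions in $C([0,T];B^{1/2}_{2,\ell}\cap L^3)$.
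\end{theorem}

Our starting point is the treatment of (\ref{dc}) by Naito \cite{Nai}. He rescales a self-similar profile of the heat equation by a power and a logarithm, and shoots toward the origin. A monotone energy keeps the rescaled profile away from zero. The resulting singular solution belongs to the critical class locally, and differs from the regular solution with the same initial value. We carry this argument over to standing waves to prove Theorem \ref{thm1} (ii) and Theorem \ref{thm3}.

Our uniqueness proofs have the pattern of the removability arguments in \cite[Lemmas 4.3 and 4.5]{Nai}: smallness of the potential yields a Gronwall inequality in the logarithm of the scale, and hence the gain of a power. To obtain such an inequality without positivity or symmetry, we use the fact that the difference of two solutions is in $L^2$ at the \emph{final} time $T$. This permits estimates of the Duhamel integral outside the range of the inhomogeneous Strichartz inequalities (Lemmas \ref{lem:mod} and \ref{lem:dd}). Lemma \ref{lem:mod} is a space-time relative of the results of Agmon \cite{Agm} and Goldberg \cite{Gol} on the Helmholtz equation with a source whose Fourier transform vanishes on the sphere. Lemma \ref{lem:dd} is a form of the double Duhamel argument of \cite{CKSTT}, localized in space as in \cite{KiVi}.

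For $f(u)=\pm|u|^{p-1}u$ with $p\leq1+4/N$, each $u_0\in L^2$ gives rise to a local solution with constant $L^2$ norm \cite{Tsu,CaWe}. Applying Theorem \ref{thm1} (i) from each initial time, and Theorem \ref{thm1} (ii) with $u_0=0$, we arrive at the following consequence.

\begin{corollary}
Let $f(u)=\pm|u|^{p-1}u$ with $1<p\leq\min\{2,1+4/N\}$. If $(N,p)\neq(4,2)$, every solution in $C([0,T];L^2)$ conserves the $L^2$ norm. For the focusing equation with $(N,p)=(4,2)$, this is false.
\end{corollary}

Section 2 contains the integral form of (\ref{nls}) and the change of variables for standing waves. In Section 3 we construct singular standing waves and prove the nonuniqueness statements. Section 4 is devoted to estimates of the Duhamel integral. We prove Theorem \ref{thm2} in Section 5, and complete the proof of Theorem \ref{thm1} in Section 6.

\section{Transformation of the equation}

In this section we rewrite (\ref{nls}) in the two forms used later. We write $\|\cdot\|_\rho$ for the norm of $L^\rho(\R^N)$, $\rho'$ for the conjugate exponent, and $L^aL^\rho$ for $L^a(0,T;L^\rho(\R^N))$. Put
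$$
\cD F(t)=\int_0^te^{i(t-t')\Delta}F(t')\,dt'.
$$
If $u\in C([0,T];L^2\cap L^q)$ with $q\geq\max\{2,p\}$, then $f(u(t))$ is bounded in $L^1+L^2\subset H^{-N}$, and (\ref{nls}) is equivalent to
\begin{equation}
u=e^{it\Delta}u_0-i\cD f(u).
\label{int}
\end{equation}
We call $\rho\in[2,\infty)$ \emph{admissible} if
$$
b(\rho)=\frac N2\left(\frac12-\frac1\rho\right)\leq\frac12.
$$
For $N\geq3$ this means $\rho\leq2^*=2N/(N-2)$. For admissible $\rho$ and $\mu$, the Strichartz estimates \cite{KeTa} state that
\begin{equation}
\|e^{it\Delta}\phi\|_{L^{1/b(\rho)}L^\rho}\leq C\|\phi\|_2,\qquad
\|\cD F\|_{L^{1/b(\rho)}L^\rho}\leq C\|F\|_{L^{1/(1-b(\mu))}L^{\mu'}},
\label{str}
\end{equation}
with $C$ independent of $T$, and that $\cD F\in C([0,T];L^2)$ when the last norm is finite. In particular,
\begin{equation}
\|\cD F\|_{L^\infty L^2}+\|\cD F\|_{L^2L^\rho}\leq C\|F\|_{L^2L^{\mu'}}\quad\mbox{if}\ T\leq1.
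\label{str2}
\end{equation}
We shall use without comment that, if $|F|\leq g_1+g_2$ with $g_1,g_2\geq0$, then $F=F_1+F_2$ with $|F_i|\leq g_i$.

Next let $N\in\{3,4\}$, $p=N/(N-2)$ and $f(u)=-|u|^{p-1}u$. For $Q>0$, the function $e^{it}Q(|x|)$ solves the equation for $x\neq0$ if
\begin{equation}
Q''+\frac{N-1}{r}Q'-Q+Q^p=0\quad\mbox{for}\ r>0.
\label{Q}
\end{equation}
Put $k=(N-2)/2=1/(p-1)$. As in \cite[Section 2]{Nai}, we set
\begin{equation}
W(\sigma)=r^{N-2}\sigma^kQ(r),\qquad \sigma=-\log r>0.
\label{W}
\end{equation}
Then (\ref{Q}) becomes
$$
\sigma W''+2k(\sigma-1)W'+B(\sigma)W+W^p=0,\qquad
B(\sigma)=-2k^2+\frac{k(k+1)}{\sigma}-\sigma e^{-2\sigma}.
$$
The energy
$$
\cE(\sigma)=\frac\sigma2W'^2+\frac{B(\sigma)}2W^2+\frac{W^{p+1}}{p+1}
$$
satisfies $\cE'=(\frac12-2k(\sigma-1))W'^2+\frac12B'W^2$. Since $B$ eventually decreases to $-2k^2$, there exists $\sigma_*>0$, depending only on $N$, such that
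\begin{equation}
\cE'(\sigma)\leq0\quad\mbox{and}\quad B(\sigma)\geq-2k^2\quad\mbox{for}\ \sigma\geq\sigma_*.
\label{mono}
\end{equation}

Away from the origin we use $\Gamma(r)=r^{-k}K_k(r)$, where $K_k$ is the modified Bessel function. It solves the linear part of (\ref{Q}), and $\Gamma(r)\sim cr^{-(N-1)/2}e^{-r}$ as $r\to\infty$. For $Q=\Gamma z$, equation (\ref{Q}) reads
\begin{equation}
(\eta z')'+\eta\Gamma^{p-1}z^p=0,\qquad \eta(r)=r^{N-1}\Gamma(r)^2.
\label{z}
\end{equation}

\section{Existence of singular solutions and nonuniqueness}

In this section we prove Theorem \ref{thm1} (ii) and Theorem \ref{thm3} by means of the following solution. The singular rate in it goes back to Aviles \cite{Avi}, and singular solutions of (\ref{Q}) have been studied in \cite{JPY}. We give a direct proof along the lines of \cite[Lemma 3.5 and Proposition 3.6]{Nai}.

\begin{proposition}
\label{prp:Q}
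Let $N\in\{3,4\}$ and $p=N/(N-2)$. Then $(\ref{Q})$ has a positive solution such that $Q$ and $Q'$ decay exponentially at infinity and, for small $r$,
\begin{equation}
C^{-1}\leq r^{N-2}|\log r|^kQ(r)\leq C,\qquad r^{N-1}|\log r|^k|Q'(r)|\leq C.
\label{Qb}
\end{equation}
As a function on $\R^N$, $Q$ belongs to $L^2\cap L^p$ and to no $L^\rho$ with $\rho>p$. Furthermore, $e^{it}Q$ solves $(\ref{nls})$ with $f(u)=-|u|^{p-1}u$ and $u_0=Q$.
\end{proposition}

We begin with the exterior region.

\begin{lemma}
\label{lem:ext}
Let $r_0>0$. For all small $\alpha>0$, $(\ref{z})$ has a solution on $[r_0,\infty)$ satisfying $\alpha/2\leq z\leq\alpha$ and $0\leq z'\leq z$.
\end{lemma}

\begin{proof}
Since $\eta(r)\sim c^2e^{-2r}$, the function $h(r)=\eta(r)^{-1}\int_r^\infty\eta\Gamma^{p-1}$ is bounded and integrable on $[r_0,\infty)$. If $2p\alpha^{p-1}\int_{r_0}^\infty h\leq1$, then
$$
z\mapsto\alpha-\int_r^\infty\frac1{\eta(r_1)}\int_{r_1}^\infty(\eta\Gamma^{p-1}z^p)(r_2)\,dr_2\,dr_1
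$$
maps $\{z\in C[r_0,\infty):\alpha/2\leq z\leq\alpha\}$ into itself and is a contraction for the supremum norm. The fixed point solves (\ref{z}), and $0\leq z'\leq\alpha^ph\leq\alpha/2$ for small $\alpha$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prp:Q}]
Fix $\sigma_0\geq\sigma_*$ so large that
$$
\sigma_0(k/\sigma_0+e^{-\sigma_0})^2+B(\sigma_0)\leq-k^2.
$$
Put $r_0=e^{-\sigma_0}$, and let $Q=\Gamma z$ with $z$ from Lemma \ref{lem:ext}. We have $(r^kK_k)'=-r^kK_{k-1}$, and $0<K_{k-1}\leq K_k$ for $k=1/2,1$. Hence, at $r=r_0$,
$$
\left|\frac{W'}{W}\right|=\left|\frac k{\sigma_0}+r_0\frac{K_{k-1}}{K_k}-r_0\frac{z'}{z}\right|\leq\frac k{\sigma_0}+e^{-\sigma_0}.
$$
As $W(\sigma_0)=O(\alpha)$, we can fix $\alpha$ so that
$$
\cE(\sigma_0)\leq-\frac{k^2}2W(\sigma_0)^2+\frac{W(\sigma_0)^{p+1}}{p+1}<0.
$$
Continue the solution to $\sigma>\sigma_0$. By (\ref{mono}), as long as it exists and is positive,
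$$
\frac\sigma2W'^2-k^2W^2+\frac{W^{p+1}}{p+1}\leq\cE(\sigma_0)<0.
$$
Thus $W$ stays between two positive constants and $W'$ is bounded. The solution therefore exists for all $\sigma\geq\sigma_0$, and (\ref{Qb}) holds. The decay at infinity follows from that of $\Gamma$ and $\Gamma'$.

Near the origin $Q^p$ is comparable to $r^{-N}|\log r|^{-N/2}$. Since $p\geq2$, this gives the integrability statements. Finally, $r^{N-1}(Q+|Q'|)\to0$ as $r\to0$, so Green's formula shows that $\Delta Q-Q+Q^p=0$ in the sense of distributions on $\R^N$.
\end{proof}

To reach arbitrary initial values we perturb the singular solution, as was done for the heat equation in \cite{MaTe}.

\begin{proof}[Proof of Theorem \ref{thm1} {\rm (ii)}]
Let $N=4$, $S=e^{it}Q$ and $Y=L^2L^4\cap L^3L^3$. Define
$$
\Lambda y=e^{it\Delta}(u_0-Q)-i\cD\big(f(S+y)-f(S)\big).
$$
We have $|f(S+y_1)-f(S+y_2)|\leq(2Q+|y_1|+|y_2|)|y_1-y_2|$. Estimate the contribution of $Q\one_{\{Q>M\}}$ in $L^2L^{4/3}$ and the rest in $L^{3/2}L^{3/2}$. By (\ref{str}), $\|\Lambda y_1-\Lambda y_2\|_Y$ is at most
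$$
C\left(\|Q\one_{\{Q>M\}}\|_2+T^{1/3}\|Q\one_{\{Q\leq M\}}\|_3+\|y_1\|_Y+\|y_2\|_Y\right)\|y_1-y_2\|_Y.
$$
Also $\|\Lambda0\|_Y\to0$ as $T\to0$. Taking $M$ large and then $T$ small, we find that $\Lambda$ is a contraction of a small ball of $Y$. Its fixed point $y$ lies in $C([0,T];L^2)$, and $u=S+y$ solves (\ref{nls}). Since $Q\notin L^3$, we have $u(t)\notin L^3$ for almost every $t$.

For $\tau\in[0,T]$, the same argument with $Q$ replaced by $0$ gives a solution in $Y$, continuous in $L^2$, with initial value $u(\tau)$. Its existence time $T_1\leq T$ can be chosen independent of $\tau$, because $u([0,T])$ is compact in $L^2$. For $0\leq\tau\leq T_1$, let $u^\tau$ agree with $u$ up to time $\tau$ and follow this solution afterwards. Then $u^\tau\in C([0,T_1];L^2)$ solves (\ref{nls}). For almost every $t$, we have $u^\tau(t)\in L^3$ if and only if $t>\tau$. Hence these solutions are distinct.
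\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
We may assume $2<\ell\leq3$, so that $B^{1/2}_{2,\ell}(\R^3)\subset L^3$. Let $\delta_h\phi=\phi(\cdot+h)-\phi$ for $h\in\R^3$. For a space $Y$ whose norm is invariant under spatial translations, put
$$
\|\phi\|_{\widetilde Y}=\|\phi\|_Y+\left(\int_{\R^3}\big(|h|^{-1/2}\|\delta_h\phi\|_Y\big)^\ell\frac{dh}{|h|^3}\right)^{1/\ell}.
$$
When $Y=L^\rho$, this is a norm of $B^{1/2}_{\rho,\ell}$. By (\ref{Qb}), for small $|h|$,
$$
\|\delta_hQ\|_2^2\leq C\int_{|x|<3|h|}Q^2dx+|h|^2\int_{|x|>|h|}|\nabla Q|^2dx\leq\frac{C|h|}{\log(1/|h|)}.
$$
Since $\ell>2$, we obtain $Q\in B^{1/2}_{2,\ell}$. Thus $e^{it}Q$ is a solution in the required class.

A second solution with $u_0=Q$ comes from the usual iteration; compare \cite{Pla}. Take $Y=L^5L^{30/11}\cap L^{10/3}L^{10/3}$. The embedding $B^{1/2}_{30/11,\ell}\subset L^5$ and Minkowski's inequality, both valid for $\ell\leq5$, give $\|u\|_{L^5L^5}\leq C\|u\|_{\widetilde Y}$. The function $\delta_h(u_1\bar u_2u_3)$ is a sum of three products, each containing one difference. Place that factor in $L^{10/3}L^{10/3}$ and the other two in $L^5L^5$. The product lies in $L^{10/7}L^{10/7}$, and (\ref{str}) yields
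$$
\|\cD(u_1\bar u_2u_3)\|_{\widetilde Z}\leq C\|u_1\|_{\widetilde Y}\|u_2\|_{\widetilde Y}\|u_3\|_{\widetilde Y},\qquad Z=Y\cap C([0,T];L^2).
$$
Moreover $e^{it\Delta}Q\in\widetilde Z$, and $\|e^{it\Delta}Q\|_{\widetilde Y}\to0$ as $T\to0$ by dominated convergence. For small $T$, a contraction in $\widetilde Y$ now gives a solution $u$ of (\ref{int}). It belongs to $\widetilde Z\subset C([0,T];B^{1/2}_{2,\ell})$. Since $u\in L^5L^5$ and $Q\notin L^5$, it differs from $e^{it}Q$.
\end{proof}

\section{Preliminary results on the Duhamel integral}

In this section we show that the condition $\cD F(T)\in L^2$ improves the integrability of $\cD F$. From now on $T\leq1$, source terms are extended by zero outside $(0,T)$, and $r$ denotes a Lebesgue exponent. For $1\leq m\leq2$, put $\theta(m)=N(1/m-1/2)$.

We recall a fact from real interpolation \cite[Sections 1.18.4 and 1.18.6]{Tri}. If $m_-\neq m_+$ belong to $(1,\infty)$ and $2/m=1/m_-+1/m_+$, then
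$$
(L^2L^{m_-},L^2L^{m_+})_{1/2,2}=L^2L^{m,2},
$$
where $L^{m,2}$ is the Lorentz space. Let $\delta>0$, and define
$$
\kappa_F(\lam)=\inf\{\lam^\delta\|F_-\|_{L^2L^{m_-}}+\lam^{-\delta}\|F_+\|_{L^2L^{m_+}}:F=F_-+F_+\}.
$$
The infimum may be restricted to $|F_\pm|\leq|F|$. The $K$-method and the $J$-method give, respectively,
\begin{align}
\sum_{j\in\Z}\kappa_F(2^j\lam)^2&\leq C\|F\|_{L^2L^m}^2&&\mbox{if}\ m\leq2,\ \lam>0,\label{K}\\
\Big\|\sum_jw_j\Big\|_{L^2L^m}^2&\leq C\sum_j\max_\pm\big(2^{\mp\delta j}\|w_j\|_{L^2L^{m_\pm}}\big)^2&&\mbox{if}\ m\geq2.\label{J}
\end{align}

The first lemma is the argument of Keel and Tao \cite{KeTa}, applied at other exponents. Its consequence (\ref{fv}) is contained in \cite{Fos,Vil}. For $F,G\in L^2L^2$ and $\lam>0$, put
$$
I_\lam(F,G)=\iint_{\lam<t-t'\leq2\lam}\langle e^{-it'\Delta}F(t'),e^{-it\Delta}G(t)\rangle\,dt'dt.
$$

\begin{lemma}
\label{lem:KT}
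Let $N\geq3$. Assume that $(\theta(m_1),\theta(m_2))$ lies in the open quadrilateral with vertices $(0,0)$, $(1,0)$, $(N/2,N/2)$, $(0,1)$, and put $\theta=(\theta(m_1)+\theta(m_2))/2$. Then, for all $\lam>0$,
\begin{equation}
\sum_{j\in\Z}(2^j\lam)^{\theta-1}|I_{2^j\lam}(F,G)|\leq C\|F\|_{L^2L^{m_1}}\|G\|_{L^2L^{m_2}}.
\label{KT}
\end{equation}
In particular, there exists $\rho_0\in(2,2^*)$ such that
\begin{equation}
\|\cD F\|_{L^2L^{\rho_0}}\leq C\|F\|_{L^2L^{m_0}},\qquad\mbox{where}\quad\frac1{m_0}=\frac1{\rho_0}+\frac2N<1.
\label{fv}
\end{equation}
\end{lemma}

\begin{proof}
We first check that
\begin{equation}
|I_\lam(F,G)|\leq C\lam^{1-\theta}\|F\|_{L^2L^{m_1}}\|G\|_{L^2L^{m_2}}
\label{one}
\end{equation}
at the vertices. At $(0,0)$ this follows from unitarity, and at $(N/2,N/2)$ from $\|e^{it\Delta}\|_{L^1\to L^\infty}\leq C|t|^{-N/2}$. At $(1,0)$ we have $m_1=(2^*)'$ and $m_2=2$, and (\ref{str}) gives
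$$
|I_\lam(F,G)|\leq C\int\|F\|_{L^2(t-2\lam,t-\lam;L^{m_1})}\|G(t)\|_2\,dt\leq C\lam^{1/2}\|F\|_{L^2L^{m_1}}\|G\|_{L^2L^2}.
$$
The vertex $(0,1)$ is symmetric. By complex interpolation, (\ref{one}) holds in the whole quadrilateral.

At an interior point, take $\delta$ small and define $m_{i,\pm}$ by $\theta(m_{i,\pm})=\theta(m_i)\pm2\delta$. Applying (\ref{one}) to the four pairs $(F_\pm,G_\pm)$, we obtain $\lam^{\theta-1}|I_\lam(F,G)|\leq C\kappa_F(\lam)\kappa_G(\lam)$. Then (\ref{KT}) follows from (\ref{K}) and the Cauchy--Schwarz inequality.

For $m_1=m_0$ and $m_2=\rho_0'$ we have $\theta=1$. As $\rho_0\to2^*$, the corresponding point tends to the interior point $(1,1)$. Since $\int\langle\cD F,G\rangle dt=\sum_jI_{2^j}(F,G)$, duality and density give (\ref{fv}).
\end{proof}

For $F\in L^1(0,T;L^1+L^2)$ and integers $j\geq0$, define
$$
\gamma(t)=\int_{-\infty}^te^{-it'\Delta}F(t')\,dt',\qquad
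d_j(F)=\sup_{0<\tau\leq2^{-j}}\|\gamma-\gamma(\cdot-\tau)\|_{L^2(\R;L^2)}\in[0,\infty].
$$
When $N\geq3$, we consider exponents $r$ with
\begin{equation}
2\leq r<2^*\quad\mbox{and}\quad r>\frac N{N-2}.
\label{r}
\end{equation}
For such $r$, we put $b=b(r)$, $\nu=1/2-b>0$, $1/m=1/r+2/N$, and
$$
D_n(F)=\Big(\sum_{j\geq n}2^{2bj}d_j(F)^2\Big)^{1/2}\quad\mbox{if}\ r>2,\qquad D_n(F)=d_n(F)\quad\mbox{if}\ r=2.
$$
Then $1<m<2$ and $1<\theta(m)=2-2b<N/2$. Both $d_j$ and $D_n$ are subadditive in $F$.

\begin{lemma}
\label{lem:mod}
{\rm (i)} If $\mu$ is admissible, then $d_j(F)\leq C2^{-j/2}\|F\|_{L^2L^{\mu'}}$.

{\rm (ii)} Let $N\geq3$, and let $r$ satisfy $(\ref{r})$. If $F\in L^2L^m$ and $\cD F(T)\in L^2$, then
$$
D_n(F)\leq C\big(2^{-\nu n}\|\cD F(T)\|_2+\|F\|_{L^2L^m}\big)\quad\mbox{for}\ n\geq0.
$$

{\rm (iii)} Let $N\leq3$ and $0<\beta<\min\{1/2,1-N/4\}$. If $F\in L^2L^1$ and $\cD F(T)\in L^2$, then $d_j(F)\leq C2^{-\beta j}(\|\cD F(T)\|_2+\|F\|_{L^2L^1})$.
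\end{lemma}

\begin{proof}
By (\ref{str2}), $\|\gamma(t)-\gamma(t-\tau)\|_2\leq C\|F\|_{L^2(t-\tau,t;L^{\mu'})}$ for $\tau\leq1$. Squaring and integrating in $t$, we get (i).

For (ii) and (iii), replace $F$ by $e^{\vep\Delta}F$. This does not increase the right-hand sides, and $d_j(e^{\vep\Delta}F)$ increases to $d_j(F)$ as $\vep\downarrow0$. So we may assume that $F\in L^2L^2$. Put
$$
g(t,t')=\langle e^{-it'\Delta}F(t'),e^{-it\Delta}F(t)\rangle,\qquad J_\lam=\iint_{t-t'>\lam}g(t,t')\,dt'dt.
$$
We have $\iint g=\|\cD F(T)\|_2^2$ and $(\tau-|t|)_+=\tau-\int_0^\tau\one_{\{|t|>\lam\}}d\lam$. Fubini's theorem therefore gives the identity
\begin{equation}
\begin{split}
\|\gamma-\gamma(\cdot-\tau)\|_{L^2(\R;L^2)}^2&=\iint(\tau-|t-t'|)_+\,g(t,t')\,dt'dt\\
&=\tau\|\cD F(T)\|_2^2-2\,{\rm Re}\int_0^\tau J_\lam\,d\lam.
\end{split}
\label{id}
\end{equation}
Consequently,
\begin{equation}
d_j(F)^2\leq2^{-j}\|\cD F(T)\|_2^2+2\int_0^{2^{-j}}|J_\lam|\,d\lam.
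\label{dj}
\end{equation}

In case (ii), Lemma \ref{lem:KT} applies with $m_1=m_2=m$ and $\theta=2-2b$. Integrating (\ref{KT}) over $1<\lam<2$ against $d\lam/\lam$, we obtain
$$
\int_0^\infty\lam^{-2b}|I_\lam(F,F)|\,d\lam\leq C\|F\|_{L^2L^m}^2.
$$
Since $J_\lam=\sum_{j\geq0}I_{2^j\lam}(F,F)$ and $2b<1$, it follows that
$$
\int_0^\infty\lam^{-2b}|J_\lam|\,d\lam\leq C\sum_{j\geq0}2^{-(1-2b)j}\|F\|_{L^2L^m}^2\leq C\|F\|_{L^2L^m}^2.
$$
If $b=0$, this and (\ref{dj}) prove (ii). If $b>0$, we multiply (\ref{dj}) by $2^{2bj}$, sum over $j\geq n$, and use $\sum_{2^j\leq1/\lam}2^{2bj}\leq C\lam^{-2b}$.

In case (iii), put $\theta=2-2\beta$, so that $\max\{1,N/2\}<\theta<2$. As $T\leq1$, the dispersive estimate gives $|g(t,t')|\leq C|t-t'|^{-\theta}\|F(t)\|_1\|F(t')\|_1$. Hence $|J_\lam|\leq C\lam^{1-\theta}\|F\|_{L^2L^1}^2$, and (\ref{dj}) yields the claim.
\end{proof}

The next lemma converts bounds for $d_j$ into integrability.

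\begin{lemma}
\label{lem:tr}
Assume that $w=\cD F\in C([0,T];L^2)$.

{\rm (i)} If $\rho$ is admissible, then $\|w\|_{L^2L^\rho}\leq C\sum_{j\geq0}2^{b(\rho)j}d_j(F)$.

{\rm (ii)} Let $N\geq3$, and let $r$ satisfy $(\ref{r})$. For each $n\geq0$ one can write $w=w^\flat+w^\sharp$ with
$$
\|w^\flat\|_{L^2L^{2^*}}\leq C\sum_{0\leq j<n}2^{j/2}d_j(F),\qquad\|w^\sharp\|_{L^2L^r}\leq CD_n(F).
$$
\end{lemma}

\begin{proof}
Here $\gamma\in C(\R;L^2)$, and $\gamma(t)=0$ for $t\leq0$. Write $d_j=d_j(F)$, and let $\gamma_j(t)=2^j\int_0^{2^{-j}}\gamma(t-\tau)d\tau$. In the norm of $L^2(\R;L^2)$ we have $\|\gamma-\gamma_j\|\leq d_j$ and $\|\gamma_j'\|\leq2^jd_j$. Put $g_0=\gamma_1$ and $g_j=\gamma_{j+1}-\gamma_j$ for $j\geq1$. Since $g_0(0)=0$ and $d_j$ is nonincreasing,
$$
\|g_j\|_{L^2(0,1;L^2)}+2^{-j}\|g_j'\|_{L^2(0,1;L^2)}\leq Cd_j\quad\mbox{for}\ j\geq0.
$$
With $w_j(t)=e^{it\Delta}g_j(t)$, we have $w=\sum_jw_j$ in $L^2L^2$. On an interval $I$ of length $2^{-j}$, H\"older's inequality and (\ref{str}) give
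\begin{align*}
\|w_j\|_{L^2(I;L^\rho)}&\leq C|I|^{1/2-b(\rho)}\Big(\inf_I\|g_j\|_2+\int_I\|g_j'\|_2\,dt\Big)\\
&\leq C2^{b(\rho)j}\big(\|g_j\|_{L^2(I;L^2)}+2^{-j}\|g_j'\|_{L^2(I;L^2)}\big).
\end{align*}
Summing the squares over a partition of $(0,1)$, we obtain
\begin{equation}
\|w_j\|_{L^2L^\rho}\leq C2^{b(\rho)j}d_j.
\label{wj}
\end{equation}
This proves (i), and also the bound for $w^\flat=\sum_{j<n}w_j$.

Let $w^\sharp=\sum_{j\geq n}w_j$. If $r>2$, we apply (\ref{J}) and (\ref{wj}) with the two exponents determined by $b(\rho)=b\pm\delta$, where $\delta$ is small. If $r=2$ and $n\geq1$, then $w^\sharp=e^{it\Delta}(\gamma-\gamma_n)$ has norm at most $d_n$. For $r=2$ and $n=0$, we add the bound for $w_0$ to the case $n=1$.
\end{proof}

Finally, we record a discrete Gronwall inequality. If $0\leq x_n<\infty$ and $0<\delta<1$, then
\begin{equation}
x_n\leq A+\delta\sum_{j=0}^nx_j\quad(n\geq0)\qquad\mbox{implies}\qquad x_n\leq A(1-\delta)^{-n-1}.
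\label{gr}
\end{equation}
Indeed, $S_n=A+\delta\sum_{j=0}^nx_j$ satisfies $S_{-1}=A$ and $S_n-S_{n-1}\leq\delta S_n$.

\section{Uniqueness in Lebesgue spaces: Proof of Theorem \ref{thm2}}

In this section we regard the difference of two solutions as a solution of a linear inequality. Theorem \ref{thm2} will be reduced to the following statement.

\begin{proposition}
\label{prp:lin}
Let $N\geq3$, and let $r$ satisfy $(\ref{r})$. There exists $\vep=\vep(N,r)>0$ with the following property. Assume that $w=\cD F\in C([0,T];L^2)\cap L^2L^r$ and
\begin{equation}
|F|\leq(K+V)|w|,
\label{ineq}
\end{equation}
where $K\geq0$ is a constant, $V\geq0$ and $\|V\|_{L^\infty L^{N/2}}\leq\vep$. Then $w=0$.
\end{proposition}

For $N\geq5$ one may take $r=2$, so that no extra integrability is required. The proof ends with the standard uniqueness argument in Strichartz spaces, which we state first.

\begin{lemma}
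\label{lem:std}
Let $N\geq1$, let $\rho>2$ be admissible, and put $1/a=1-2/\rho$. Assume that $w=\cD F\in C([0,T];L^2)\cap L^2L^\rho$ satisfies $(\ref{ineq})$. If $\|V\|_{L^\infty L^a}$ is smaller than a positive constant depending only on $N$ and $\rho$, then $w=0$.
\end{lemma}

\begin{proof}
By (\ref{str}), (\ref{str2}) and H\"older's inequality,
$$
\|w(t)\|_2+\|w\|_{L^2(0,t;L^\rho)}\leq CK\int_0^t\|w(t')\|_2\,dt'+C\|V\|_{L^\infty L^a}\|w\|_{L^2(0,t;L^\rho)}.
$$
We absorb the last term and apply Gronwall's lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prp:lin}]
Write $F=F_0+V_*w$ with $|F_0|\leq K|w|$ and $|V_*|\leq V$, and put $A=\|w(T)\|_2+K\|w\|_{L^2L^2}$. The constants $C$ below depend only on $N$ and $r$. We have $V_*w\in L^2L^m$ and $\cD(V_*w)(T)=w(T)-\cD F_0(T)\in L^2$. By Lemma \ref{lem:mod} (i) and (ii), the numbers
$$
x_n=2^{\nu n}D_n(F)
$$
are finite. Observe that $2^{n/2}d_n(F)\leq x_n$.

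Fix $n$, and decompose $w$ by Lemma \ref{lem:tr} (ii). Then $F=G+H$ with $G=F_0+V_*w^\flat$ and $H=V_*w^\sharp$. By H\"older's inequality,
$$
\|V_*w^\flat\|_{L^2L^{(2^*)'}}\leq C\vep\sum_{j<n}x_j,\qquad\|H\|_{L^2L^m}\leq C\vep2^{-\nu n}x_n.
$$
From (\ref{str2}) and Lemma \ref{lem:mod} (i), we get
$$
\|\cD G(T)\|_2+2^{\nu n}D_n(G)\leq CA+C\vep\sum_{j<n}x_j.
$$
The function $\cD H(T)=w(T)-\cD G(T)$ obeys the same bound in $L^2$. Applying Lemma \ref{lem:mod} (ii) to $H$ and adding the estimates for $G$ and $H$, we arrive at
$$
x_n\leq CA+C\vep\sum_{j\leq n}x_j.
$$
Hence (\ref{gr}) gives $d_n(F)\leq CA2^{-n/2}(1-C\vep)^{-n-1}$. Let $\rho_0$ be the exponent in (\ref{fv}). Since $b(\rho_0)<1/2$, Lemma \ref{lem:tr} (i) shows that $w\in L^2L^{\rho_0}$ if $\vep$ is small.

By (\ref{fv}) and (\ref{str2}), for small $\vep$ the operator $Ly=\cD(V_*y)$ has norm at most $1/2$ on both $L^2L^{\rho_0}$ and $L^2L^{2^*}$. The function $\cD F_0$ belongs to both spaces, and $w=\cD F_0+Lw$. Therefore $w=\sum_{j\geq0}L^j\cD F_0$ in $L^2L^{\rho_0}$, and the series also converges in $L^2L^{2^*}$. Lemma \ref{lem:std} with $\rho=2^*$ and $a=N/2$ now gives $w=0$.
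\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
It is enough to consider $T\leq1$. Let $u$ and $v$ be two solutions, and put
$$
w=u-v,\qquad F=-i(f(u)-f(v)),\qquad U=|u|+|v|.
$$
Then $w=\cD F$. For every $M\geq1$, (\ref{ineq}) holds with
$$
K_M=C_f(1+2M^{p-1}),\qquad V_M=2C_fU^{p-1}\one_{\{U>M\}}.
$$
The set $U([0,T])$ is compact in $L^q$, so $\int_{\{U>M\}}U^qdx\to0$ uniformly in $t$. Thus
\begin{equation}
\lim_{M\to\infty}\|V_M\|_{L^\infty L^a}=0\quad\mbox{for}\ 1\leq a\leq\frac q{p-1}.
\label{small}
\end{equation}
If $N\geq3$, this includes $a=N/2$. If in addition $q>N/(N-2)$, some $r\in[2,q]$ satisfies (\ref{r}), and Proposition \ref{prp:lin} gives $w=0$.

It remains to treat $N\leq2$, and $N\in\{3,4\}$ with $q\leq N/(N-2)$. Write $F=F_0+F_1$ with $|F_0|\leq K_1|w|$ and $|F_1|\leq V_1|w|$. Then $F_0\in L^2L^2$, $\cD F_1(T)\in L^2$, and $F_1\in L^\infty L^m$ for $1\leq m\leq q/p$. We claim that
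\begin{equation}
F_1\in L^2L^m\quad\mbox{for all $m>1$ close to $1$}.
\label{claim}
\end{equation}
This is clear if $q>p$. If $q=p$, the exclusion of (\ref{dc}) leaves only $N\leq2$, or $N=3$ and $q<3$. In both cases $b(q)<\min\{1/2,1-N/4\}$. Lemma \ref{lem:mod} (i), (iii) and Lemma \ref{lem:tr} (i) then give $w\in L^2L^\rho$ for some $\rho>q$. Since $V_1\in L^\infty L^{q'}$ and $1/q'+1/\rho<1$, we obtain (\ref{claim}).

Let $N\in\{3,4\}$. For $m>1$ close to $1$, the exponent given by $1/r=1/m-2/N$ satisfies (\ref{r}). By (\ref{claim}) and Lemma \ref{lem:mod} we have $D_0(F)<\infty$, so Lemma \ref{lem:tr} (ii) with $n=0$ gives $w\in L^2L^r$. Proposition \ref{prp:lin} and (\ref{small}) imply $w=0$.

Let $N\leq2$. Every exponent in $[2,\infty)$ is admissible, so (\ref{claim}) and (\ref{str2}) give $w\in L^2L^\rho$ for all $2\leq\rho<\infty$. We conclude by (\ref{small}) and Lemma \ref{lem:std} with $a=q/(p-1)>1$.
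\end{proof}

\section{The cubic case in three dimensions: Proof of Theorem \ref{thm1}}

In this section $N=3$. Proposition \ref{prp:lin} requires $w\in L^2L^r$ for some $r>3$, whereas the Sobolev embedding of $H^{1/2}$ stops at $r=3$. The next proposition supplies the missing integrability.

\begin{proposition}
\label{prp:cub}
There exists $\vep>0$ with the following property. Let $w$, $h_1$, $h_2$ belong to $C([0,T];H^{1/2}(\R^3))$. Assume that $w=\cD F$ and, for some constant $K\geq0$,
$$
|F|\leq(K+|h_1|^2+|h_2|^2)|w|,\qquad\sup_t\|h_i(t)\|_{H^{1/2}}^2\leq\vep\quad(i=1,2).
$$
Then $w\in L^2L^r$ for $2\leq r<10/3$.
\end{proposition}

Two lemmas enter the proof. To measure concentration on small balls, put
$$
[\phi]_R=\sup_{x_0\in\R^3}\|\phi\|_{L^2(B(x_0,R))},\qquad\Phi_n(\phi)=\sup_{j\geq n}2^{j/2}[\phi]_{2^{-j}}.
$$
H\"older's inequality gives
\begin{equation}
\Phi_n(\phi)\leq C\|\phi\|_3\quad\mbox{and}\quad\Phi_n(\phi)\leq C2^{-n/2}\|\phi\|_6.
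\label{hol}
\end{equation}
We denote by $\cM$ the Hardy--Littlewood maximal operator in $t$.

\begin{lemma}
\label{lem:dd}
Let $H\in L^2L^1$ and $y=\cD H$, and assume that $y(T)\in L^2$. Then
$$
\|\Phi_n(y)\|_{L^2(0,T)}\leq C\big(2^{-n/2}\|y(T)\|_2+\|H\|_{L^2L^1}\big)\quad\mbox{for}\ n\geq0.
$$
\end{lemma}

\begin{proof}
Put $g(t)=\|H(t)\|_1$ and $z(t)=e^{i(t-T)\Delta}y(T)$. By (\ref{str}) and the maximal theorem, it is enough to prove
\begin{equation}
[y(t)]_R\leq C\big(R\|z(t)\|_6+R^{1/2}\cM g(t)\big)\quad\mbox{for all}\ R>0.
\label{dd}
\end{equation}
Replacing $H$ by $e^{\vep\Delta}H$ does not increase the right-hand side, so we may assume $H\in L^2L^2$.

We have $z=y+y^+$, where $y^+(t)=\int_t^Te^{i(t-t')\Delta}H(t')dt'$. With $\chi(x)=e^{-|x-x_0|^2/R^2}$, it follows that
$$
\int\chi|y|^2dx\leq\int\chi|z|^2dx+2|\langle\chi y,y^+\rangle|.
$$
The first term on the right is at most $CR^2\|z(t)\|_6^2$. For the second we write
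$$
\langle\chi y,y^+\rangle=\int_0^\infty\!\!\int_0^\infty\langle e^{i\tau'\Delta}\chi e^{i\tau\Delta}H(t-\tau),H(t+\tau')\rangle\,d\tau d\tau'.
$$
The kernel of $e^{i\tau'\Delta}\chi e^{i\tau\Delta}$ has modulus
$$
C(\tau\tau')^{-3/2}\left|\int_{\R^3}e^{-\alpha|x|^2+i\xi\cdot x}dx\right|,\qquad\alpha=\frac1{R^2}-\frac i4\left(\frac1\tau+\frac1{\tau'}\right),
$$
where $\xi$ is a real vector depending on the variables. The Gaussian integral has modulus at most $(\pi/|\alpha|)^{3/2}$. Hence the kernel is bounded by
$$
C\left(\tau+\tau'+\frac{\tau\tau'}{R^2}\right)^{-3/2}\leq C\omega(\tau)\omega(\tau'),\qquad\omega(\tau)=\min\{\tau^{-3/4},R^{3/2}\tau^{-3/2}\}.
$$
The last inequality is checked by comparing each of $\tau$ and $\tau'$ with $R^2$. The function $\omega$ is decreasing and $\int_0^\infty\omega=6R^{1/2}$. Therefore $\int_0^\infty\omega(\tau)g(t\pm\tau)d\tau\leq CR^{1/2}\cM g(t)$, and so $|\langle\chi y,y^+\rangle|\leq CR(\cM g(t))^2$. This proves (\ref{dd}).
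\end{proof}

Let $P_j$, $j\geq0$, be the inhomogeneous Littlewood--Paley projections, and put $P_{<n}=\sum_{0\leq j<n}P_j$ and $P_{\geq n}=1-P_{<n}$. The first inequality below is of Fefferman--Phong type \cite{Fef}. It is the step that distinguishes $H^{1/2}$ from the spaces in Theorem \ref{thm3}.

\begin{lemma}
\label{lem:fp}
For $h\in H^{1/2}(\R^3)$, $\phi\in L^3(\R^3)$ and $n\geq0$,
\begin{align*}
\big\||P_{\geq n}h|^2\phi\big\|_1&\leq C\|h\|_{H^{1/2}}^2\Phi_n(\phi),\\
\big\||P_{<n}h|^2\phi\big\|_{6/5}&\leq C\|h\|_{H^{1/2}}^2\sum_{0\leq j<n}2^{j/2}\Phi_j(\phi).
\end{align*}
\end{lemma}

\begin{proof}
Put $c_j=2^{j/2}\|P_jh\|_2$, so that $\sum c_j^2\leq C\|h\|_{H^{1/2}}^2$. For a Schwartz function $\psi$ and $\psi_j=2^{3j}\psi(2^j\cdot)$, a covering by cubes of side $2^{-j}$ shows that
\begin{equation}
\big\||\psi_j|*|\phi|^2\big\|_\infty\leq C2^{3j}[\phi]_{2^{-j}}^2.
\label{ker}
\end{equation}
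Choose an even $\psi$ with $P_jh=\psi_j*P_jh$ for all $j$. Then $|P_jh|^2\leq C|\psi_j|*|P_jh|^2$, and (\ref{ker}) yields
$$
\|\phi P_jh\|_2\leq C2^{3j/2}[\phi]_{2^{-j}}\|P_jh\|_2\leq C2^{j/2}c_j\Phi_j(\phi).
$$
Consequently,
$$
\big\||P_{\geq n}h|^2\phi\big\|_1\leq2\sum_{n\leq j\leq l}\|\phi P_jh\|_2\|P_lh\|_2\leq C\Phi_n(\phi)\sum_{j\leq l}2^{(j-l)/2}c_jc_l,
$$
and the last sum is at most $C\sum c_j^2$. For the second inequality we use
$$
\big\||P_{<n}h|^2\phi\big\|_{6/5}\leq\|P_{<n}h\|_3\sum_{j<n}\|\phi P_jh\|_2
$$
together with $H^{1/2}\subset L^3$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prp:cub}]
Put $A=\|w(T)\|_2+K\|w\|_{L^2L^2}$ and
$$
x_n=2^{n/2}\|\Phi_n(w)\|_{L^2(0,T)}.
$$
These numbers are finite by (\ref{hol}). Fix $n$. Since $|h_i|^2\leq2|P_{<n}h_i|^2+2|P_{\geq n}h_i|^2$, Lemma \ref{lem:fp} allows us to write $F=F_0+G+H$ with
$$
\|F_0\|_{L^2L^2}\leq A,\qquad\|G\|_{L^2L^{6/5}}\leq C\vep\sum_{j<n}x_j,\qquad\|H\|_{L^2L^1}\leq C\vep2^{-n/2}x_n.
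$$
By (\ref{str2}) and $\cD H=w-\cD(F_0+G)$, we have
$$
\|\cD(F_0+G)\|_{L^2L^6}+\|\cD H(T)\|_2\leq CA+C\vep\sum_{j<n}x_j.
$$
Apply (\ref{hol}) to $\cD(F_0+G)$ and Lemma \ref{lem:dd} to $\cD H$. The result is
$$
x_n\leq CA+C\vep\sum_{j\leq n}x_j,
$$
with an absolute constant $C$. For small $\vep$, (\ref{gr}) gives $x_n\leq CA2^{n/4}$.

By (\ref{ker}) we have $\|P_nw\|_\infty\leq C2^{3n/2}[w]_{2^{-n}}$, and so
$$
\|P_nw\|_{L^2L^\infty}\leq C2^{n/2}x_n\leq CA2^{3n/4}.
$$
We also have $\|P_nw\|_{L^2L^2}=O(2^{-n/2})$. H\"older's inequality then gives $\|P_nw\|_{L^2L^r}=O(2^{n(3/4-5/(2r))})$, which is summable for $r<10/3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Part (ii) was proved in Section 3. For (i), put $q=2N/(N-2s)$. Then $H^s\subset L^2\cap L^q$, and (\ref{range}) says that $q\geq\max\{p,N(p-1)/2\}$. Condition (\ref{dc}) holds only if $(N,p,s)$ is $(4,2,0)$ or $(3,3,1/2)$. By Theorem \ref{thm2}, it remains to consider the latter case, and we may assume $T\leq1$.

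Let $u,v\in C([0,T];H^{1/2})$ be solutions, and define $w$ and $F$ as in Section 5. By compactness, $P_{\geq n}u(t)$ and $P_{\geq n}v(t)$ tend to zero in $H^{1/2}$ uniformly in $t$. For each $n$, the functions $P_{<n}u$ and $P_{<n}v$ are bounded. Thus Proposition \ref{prp:cub} applies with $h_1=(2C_f)^{1/2}P_{\geq n}u$ and $h_2=(2C_f)^{1/2}P_{\geq n}v$ for large $n$. We obtain $w\in L^2L^r$ for some $r\in(3,10/3)$. This exponent satisfies (\ref{r}), and (\ref{small}) holds with $q=p=3$ and $a=3/2$. Proposition \ref{prp:lin} gives $w=0$.
\end{proof}

\begin{remark}
For $f(u)=\pm|u|^2u$, uniqueness also holds in the scale-invariant class $C([0,T];\dot H^{1/2}(\R^3))$. Indeed, $F\in C([0,T];L^1)$, so $P_0w=\cD P_0F$ is continuous in $L^2$, and hence $w\in C([0,T];H^{1/2})$. The rest of the proof is unchanged.
\end{remark}

\end{document}
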